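\documentclass[12pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}\newcommand{\V}{\mathcal V}
\newcommand{\cone}{\mathfrak c}\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\lead}{lead}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Proj}{Proj}\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Hom}{Hom}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{exmp}{Example}[section]
\numberwithin{equation}{section}

\title{Verlinde Polytopes and Real Polarizations\\ in Higher Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

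\begin{abstract}
We prove that the Verlinde numbers of $SU(n)$ and $Sp(n)$, for every $n$, every genus and all marked weights, count the lattice points of rational convex polytopes. For a given group and surface, these polytopes are slices of one polyhedral cone, and the moduli spaces of flat connections degenerate to the associated normal toric varieties. For $SU(n)$ we deduce that every pre-quantized moduli space obtained by reduction at a regular value has a real polarization whose Bohr--Sommerfeld fibres are counted by the Verlinde formula. This is the higher rank analogue of the theorem of Jeffrey and Weitsman for $SU(2)$.
\end{abstract}

\chapter{Introduction}

The aim of this paper is to quantize moduli spaces of flat connections of arbitrary rank in a real polarization, and to show that the result agrees with the Verlinde formula.

Alekseev, Malkin and Meinrenken \cite{AMM} realized the moduli space of flat $G$-connections on a surface of genus $h$, with boundary holonomies in conjugacy classes $\mathcal C_1,\dots,\mathcal C_s$, as the quasi-Hamiltonian quotient
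\[M=(G^{2h}\circledast\mathcal C_1\circledast\cdots\circledast\mathcal C_s)/\!/G.\]
Shahbazi \cite{Sh} pre-quantized the factors by relative gerbes, and obtained a pre-quantum line bundle $L\to M$ by fusion and reduction. To pass from $L$ to a space of states one needs a polarization. A complex structure on the surface provides one. The space of states is then the space of conformal blocks, whose dimension is the Verlinde number.

In a real polarization the states correspond to the Bohr--Sommerfeld fibres of a Lagrangian fibration. Guillemin and Sternberg \cite{GS} showed that the two quantizations have the same dimension for the flag manifolds of $U(n)$. Jeffrey and Weitsman \cite{JW} proved the same for $M$ when $G=SU(2)$, using the holonomies around the curves of a pants decomposition. In higher rank these holonomies are too few, since the moduli space of a pair of pants has positive dimension. What is missing is a convex polytope whose lattice points count fusion coefficients, together with a geometric link between this polytope and $M$.

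For ordinary tensor products such polytopes are due to Berenstein--Zelevinsky \cite{BZ} and Knutson--Tao \cite{KT}. At finite level they have been sought since the early 1990s, and were found or proposed for $SU(3)$, $Sp(2)$ and $SU(4)$ \cite{BMW,BCM,RW}. Toric degenerations of the algebra of conformal blocks are known for $SU(2)$ \cite{SX,Ma1} and for $SU(3)$ \cite{Ma2}; Manon's papers are the closest earlier work. For all $SU(n)$ there is a positive puzzle rule \cite{BKPT}, from which Fran\c cois and Tarrago \cite{FT} express the symplectic volume as a sum of volumes of many polytopes. To our knowledge, neither a single convex polytope nor the Bohr--Sommerfeld count was known in general rank.

This paper proves three results. First, the fusion coefficients of $SU(n)$ and of $Sp(n)$ count the lattice points in the slices of a rational polyhedral cone (Theorem \ref{fusion}). Second, for these groups every Verlinde number counts the lattice points of a convex polytope $\Delta$, and the moduli space degenerates to the normal toric variety of $\Delta$ (Theorem \ref{degeneration}). This includes closed surfaces and all other singular cases. Third, when $G=SU(n)$ and $M$ is a quotient at a regular value, there is a continuous map $M\to\Delta$ which is a Lagrangian torus fibration over the interior, and
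\[\#\{\text{Bohr--Sommerfeld fibres for }L^m\}=\dim H^0(M,L^m)\qquad\text{for all }m\ge1\]
(Theorem \ref{BS}).

The paper is arranged as follows. Chapter 2 gives a criterion for the leading exponents of polynomials with prescribed degree bounds to fill a rational polyhedral cone. It is enough that one explicit point lie in the interior of the cone they span. The proof uses the Cartier operator, in the spirit of the relation between Frobenius splittings and initial terms studied by Knutson \cite{Kn}. The criterion is an elementary relative of the finite generation theorem of Xu and Zhuang \cite{XZ}, which is not used here.

In Chapter 3 we write three-point conformal blocks as polynomials on a unipotent group, by the formula of Walton and Feingold--Fredenhagen \cite{FF}, and take leading exponents in root coordinates as in \cite{FFL}. The new step is to choose the unipotent group in a ``zigzag'' position relative to the affine Dynkin diagram. Two explicit polynomials then verify the criterion.

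In Chapter 4 we pass to arbitrary surfaces by Manon's degeneration \cite{Ma1}. We then carry the toric fibration back to $M$ by the gradient-Hamiltonian flow of Ruan, following Harada and Kaveh \cite{HK}.

Three questions remain for further work. The cone is effectively computable for each $n$, but we do not list its facets in closed form. We do not construct the fibration on singular moduli spaces. Finally, our argument does not cover the orthogonal and exceptional groups.

\chapter{Leading Exponents of Polynomials}

\section{Degree Functions}

Let $x=(x_1,\dots,x_d)$ and let $K$ be a field. For $0\ne f\in K[x]$, denote by $\lead(f)\in\Z^d_{\ge0}$ the lexicographically largest exponent occurring in $f$.

\begin{defn}
Suppose $y_1,\dots,y_d$ generate the ring $\Z[x]$. They are then polynomial coordinates over every field $K$. The function $\delta(f)=\deg_{y_1}f$ on $K[x]$ is called a \emph{degree function}.
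\end{defn}

Both $\lead$ and $\delta$ take products to sums. Fix degree functions $\delta_1,\dots,\delta_q$, each with its own coordinate system. We say that $f$ \emph{realizes} $(a;m)\in\Z^d\times\Z^q$ if $\lead(f)=a$ and $\delta_j(f)\le m_j$ for all $j$.

Let $\Gamma\subset\Z^{d+q}_{\ge0}$ be the semigroup of points realized over $\C$, and let $\cone\subset\R^{d+q}$ be the closed convex cone it spans. Taking $f=1$ and $f=x_i$ shows that $\Gamma$ generates the group $\Z^{d+q}$. Put
\[\one=(1,\dots,1)\in\Z^d,\qquad \kappa=(\one;2,\dots,2)\in\Z^{d+q}.\]

\begin{lem}\label{linear}
Every point of $\Gamma$ is realized over $\Q$. Conversely, suppose a point is realized over $\F_p$ for infinitely many primes $p$, by polynomials of bounded total degree. Then it lies in $\Gamma$.
\end{lem}
\begin{proof}
Fix $(a;m)$ and a bound on the total degree, and normalize the coefficient of $x^a$ to be $1$. Realizing $(a;m)$ then amounts to solving a finite system of linear equations, with integer coefficients independent of the field. Such a system is solvable over $\C$ if and only if it is solvable over $\Q$. If it is inconsistent over $\Q$, it is inconsistent modulo all but finitely many primes.
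\end{proof}

\section{The Cartier Operator}

Define an $\F_p$-linear map $\Tr:\F_p[x]\to\F_p[x]$ by
\begin{equation}\label{trace}
\Tr(x^b)=\begin{cases}x^{a-\one}&\text{if }b=pa-\one\text{ with }a\in\Z^d,\\ 0&\text{otherwise.}\end{cases}
\end{equation}
Write $dx=dx_1\wedge\dots\wedge dx_d$. The map $f\,dx\mapsto\Tr(f)\,dx$ is the Cartier operator on forms of top degree, and it does not depend on the coordinates \cite[Section 1.3]{BK}. If $\Z[y]=\Z[x]$, the Jacobian is a unit of $\Z[x]$, so $dy=\pm dx$. Hence $\Tr$ is given by formula \eqref{trace} in the coordinates $y$ as well.

\begin{lem}\label{cartier}
Let $z\in\Z^{d+q}$. If $f\in\F_p[x]$ realizes $pz-\kappa$, then $\Tr f$ realizes $z-\kappa$, and $\deg\Tr f\le(\deg f)/p$.
\end{lem}
\begin{proof}
Write $z=(a;m)$. The operator $\Tr$ strictly preserves the order of the monomials that it does not kill, and it does not kill the leading monomial $x^{pa-\one}$. Thus $\lead(\Tr f)=a-\one$.

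Now use the coordinates $y$ belonging to $\delta_j$. A surviving monomial of $f$ has $y_1$-exponent $pc-1\le pm_j-2$. Therefore $c\le m_j-1$, and its image has $y_1$-exponent $c-1\le m_j-2$. The bound on the total degree is clear from \eqref{trace}.
\end{proof}

\section{A Saturation Criterion}

\begin{prop}\label{shift}
If $z$ is a lattice point in the interior of $\cone$, then $z-\kappa\in\Gamma$.
\end{prop}
\begin{proof}
Choose $z_1,\dots,z_l\in\Gamma$ which generate the group $\Z^{d+q}$ and span a cone having $z$ in its interior. Then $Nz=\sum c_iz_i$ for some positive integers $N,c_1,\dots,c_l$. Each of the points $bz-\kappa$, $0\le b<N$, is an integer combination of the $z_i$. Dividing $p$ by $N$ with remainder, we obtain for all large $p$
\[pz-\kappa=\sum n_iz_i,\qquad n_i\in\Z_{\ge0},\quad n_i=O(p).\]
Realize $z_i$ by $f_i\in\Q[x]$ with leading coefficient $1$. For a large prime $p$, the reduction of $\prod f_i^{n_i}$ modulo $p$ realizes $pz-\kappa$ and has total degree $O(p)$. By Lemma \ref{cartier}, the point $z-\kappa$ is realized over $\F_p$ in bounded total degree. Lemma \ref{linear} completes the proof.
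\end{proof}

\begin{thm}\label{criterion}
Suppose $\kappa$ lies in the interior of $\cone$. Then
\[\Gamma=\cone\cap\Z^{d+q},\]
and $\cone$ is defined by finitely many inequalities $\ell\ge0$, where each $\ell$ is an integral linear form with $\ell(\kappa)=1$.
\end{thm}
\begin{proof}
If $z\in\cone\cap\Z^{d+q}$, then $z+\kappa$ is an interior point, so $z\in\Gamma$ by Proposition \ref{shift}.

A closed convex set with non-empty interior is the intersection of its tangent half-spaces \cite[Theorem 18.8]{Ro}. Here a half-space is tangent if it is the only supporting half-space at some boundary point. Let $\{\ell\ge0\}$ be tangent to $\cone$ at $u$. Then $\ell(u)=0$ and $\ell(\kappa)>0$, and we normalize $\ell(\kappa)=1$.

Let $b$ be a lattice point with $\ell(b)>0$. The ray $u+\R_{>0}b$ meets the interior of $\cone$, since otherwise separation would give a second supporting half-space at $u$. Hence the interior contains a ball around $b+t_0u$ for some $t_0>0$. It then contains the ball of the same radius around $b+tu$ for every $t\ge t_0$.

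By Dirichlet's approximation theorem there are $t_j\to\infty$ and lattice points $u_j$ with $u_j-t_ju\to0$. For large $j$ the point $b+u_j$ is interior, so $b+u_j-\kappa\in\Gamma$. Since $\ell(u_j)\to0$, it follows that $\ell(b)\ge1$.

Thus $1$ is the least positive element of the group $\ell(\Z^{d+q})$, and $\ell$ is integral. As $\kappa$ is interior, the forms that are non-negative on $\cone$ and equal to $1$ at $\kappa$ form a bounded set. Only finitely many of them are integral.
\end{proof}

\chapter{Polyhedral Interpretation of Fusion Coefficients}

\section{Notation from Lie Theory}

Let $G=SU(n)$ or $Sp(n)$, with $n\ge2$, and let $r$ be its rank. Weights are vectors in $\Z^n$, taken modulo $(1,\dots,1)$ for $SU(n)$. The simple roots are $\alpha_i=\varepsilon_i-\varepsilon_{i+1}$ for $i<n$, together with $\alpha_n=2\varepsilon_n$ for $Sp(n)$. In both cases $\rho=(n,n-1,\dots,1)$. Denote the Weyl group by $W$ and the highest root by $\theta$. For a weight $\mu$ and a level $k$, put
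\[\mu_i=\langle\mu,\alpha_i^\vee\rangle\quad(1\le i\le r),\qquad \mu_0=k-\langle\mu,\theta^\vee\rangle.\]
Let $P_k$ be the set of weights with $\mu_0,\dots,\mu_r\ge0$.

Let $V_\lambda$ be the irreducible module of highest weight $\lambda$, and $\lambda^*$ the highest weight of its dual. Fix a highest weight vector $v_\lambda$. Let $v_\lambda^*\in V_\lambda^*$ take the value $1$ on $v_\lambda$ and vanish on the other weight spaces.

For a root $\beta$, let $E_\beta$ be the root vector in a Chevalley basis, and $u_\beta(t)=\exp(tE_\beta)$. For $0\ne v\in V_\lambda$, let $\deg_\beta v$ be the largest $j$ with $E_\beta^jv\ne0$. If $v$ has weight $\eta$, the representation theory of $\mathfrak{sl}_2$ gives
\begin{equation}\label{sl2}
\deg_{-\beta}v=\deg_\beta v+\langle\eta,\beta^\vee\rangle.
\end{equation}
If moreover $\eta\in W\lambda$, then
\begin{equation}\label{extremal}
\deg_\beta v=\max(0,-\langle\eta,\beta^\vee\rangle).
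\end{equation}

\section{Three-Point Blocks as Polynomials}

For $\lambda,\mu,\nu\in P_k$, let $\V_k(\lambda,\mu,\nu^*)$ be the space of conformal blocks of level $k$ on the sphere with three marked points. Its dimension is the fusion coefficient $N^{(k)\,\nu}_{\lambda\mu}$.

Conformal blocks are the sections of a line bundle on the stack of quasi-parabolic bundles \cite{Pa,LS}, so they can be multiplied. Restriction to the open substack where the underlying bundle is trivial gives an embedding
\[\V_k(\lambda,\mu,\nu^*)\subset(V_\lambda\otimes V_\mu\otimes V_\nu^*)^G=\Hom_G(V_\nu\otimes V_\mu^*,V_\lambda).\]
It takes the product of sections to the Cartan product. The following description is known \cite{FF}. We recall the argument because we need the isomorphism itself.

\begin{prop}\label{blocks}
Evaluation at $v_\nu\otimes v_\mu^*$ identifies $\V_k(\lambda,\mu,\nu^*)$ with the space of $v\in V_\lambda$ of weight $\nu-\mu$ such that
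\[E_{\alpha_i}^{\mu_i+1}v=0\quad(1\le i\le r),\qquad E_{-\theta}^{\mu_0+1}v=0.\]
The identification respects products.
\end{prop}
\begin{proof}
Let $H_\nu$ be the integrable module of level $k$ and highest weight $\nu$ for the affine Lie algebra, and let $H_\mu^\vee$ be the restricted dual of $H_\mu$. By propagation of vacua \cite{Be}, the blocks are the homomorphisms $H_\nu\otimes H_\mu^\vee\to V_\lambda$, where loops act on $V_\lambda$ by evaluation at $1$.

The tensor product of a highest weight and a lowest weight Verma module is induced from a character of the Cartan subalgebra. Hence $H_\nu\otimes H_\mu^\vee$ is generated by $v_\nu\otimes v_\mu^*$, subject only to its weight and to being killed by $e_i^{\mu_i+1}$ and $f_i^{\nu_i+1}$ for $0\le i\le r$. Here $e_i,f_i$ are the affine Chevalley generators, and $e_0$ acts on $V_\lambda$ as a non-zero multiple of $E_{-\theta}$. In $V_\lambda$ the two sets of conditions are equivalent, by \eqref{sl2}.

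Finally, evaluation at $v_\nu\otimes v_\mu^*$ is the restriction of sections to one point in each of two flag manifolds, so it respects products.
\end{proof}

We are free to move this description by an element $w\in W$, to be chosen in the next section. Put
\[\psi_i=w\alpha_i\quad(1\le i\le r),\qquad\psi_0=-w\theta.\]
Let $|\psi_i|$ be the positive one of the roots $\pm\psi_i$, and set
\begin{equation}\label{m}
m_i=\mu_i\ \text{ if }\psi_i>0,\qquad m_i=\nu_i\ \text{ if }\psi_i<0.
\end{equation}
Apply a representative of $w$ to the vectors in Proposition \ref{blocks}. Since $\langle w(\nu-\mu),\psi_i^\vee\rangle=\nu_i-\mu_i$, formula \eqref{sl2} identifies $\V_k(\lambda,\mu,\nu^*)$ with the space of $v\in V_\lambda$ of weight $w(\nu-\mu)$ satisfying $\deg_{|\psi_i|}v\le m_i$ for $0\le i\le r$.

Next we choose coordinates. Let $w_0=s_{i_1}\cdots s_{i_d}$ be a reduced word for the longest element of $W$ which begins with
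\begin{equation}\label{word}
(s_1)(s_2s_1)\cdots(s_{n-1}\cdots s_2s_1).
\end{equation}
For $SU(n)$ this is the whole word. Put $w_l=s_{i_1}\cdots s_{i_l}$ for $1\le l\le d$. The positive roots are $\beta_1=\alpha_{i_1}$ and $\beta_l=w_{l-1}\alpha_{i_l}$ for $l>1$. We identify the unipotent group $U$ that they define with affine space by
\[x=u_{\beta_d}(x_d)\cdots u_{\beta_1}(x_1).\]
For $f\in\C[U]$, define
\[\delta'_i(f)=\deg_tf(u_{\alpha_i}(t)\,x)\quad(1\le i\le r),\qquad
\delta''_i(f)=\deg_tf(x\,u_{|\psi_i|}(t))\quad(0\le i\le r).\]
The product of the root subgroups, taken in any order, is an isomorphism onto $U$ over $\Z$ \cite[II.1.7]{Ja}. Placing $\alpha_i$ first, or $|\psi_i|$ last, shows that these are $2r+1$ degree functions. From now on $\Gamma$, $\cone$ and $\kappa$ refer to them.

To $v\in V_\lambda$ assign the polynomial $f_v(x)=\langle v_\lambda^*,xv\rangle$. This assignment takes Cartan products to products, and $\delta''_i(f_v)=\deg_{|\psi_i|}v$. Over the Lie algebra of $U$, the module $V_\lambda^*$ is generated by $v_\lambda^*$ with the defining relations $E_{\alpha_i}^{\lambda_i+1}v_\lambda^*=0$. Dually, $v\mapsto f_v$ is an isomorphism of $V_\lambda$ onto the space of polynomials with $\delta'_i(f)\le\lambda_i$ for all $i$. We have proved the following.

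\begin{prop}\label{polynomials}
Compatibly with products, $\V_k(\lambda,\mu,\nu^*)$ is the space of polynomials $f$ such that $\delta'_i(f)\le\lambda_i$ for $1\le i\le r$, $\delta''_i(f)\le m_i$ for $0\le i\le r$, and every exponent $a$ of $f$ satisfies
\begin{equation}\label{weight}
\lambda-\sum_la_l\beta_l=w(\nu-\mu).
\end{equation}
\end{prop}

\section{The Zigzag Chamber}

\begin{defn}
Let $\gamma$ be the permutation of $(n,\dots,1)$ whose entries, read from right to left, are $n,1,n-1,2,n-2,\dots$. Thus
\[\gamma=(\dots,\,n-2,\,2,\,n-1,\,1,\,n).\]
We take $w\in W$ to be the element with $w\rho=\gamma$.
\end{defn}

\begin{lem}\label{heights}
For $1\le i\le r$ we have $\langle\gamma,\psi_i^\vee\rangle=1$ and $|\langle\rho,\psi_i^\vee\rangle|\le2$. Moreover, $|\langle\rho,\psi_0^\vee\rangle|=1$.
\end{lem}
\begin{proof}
The first equality follows from $w\rho=\gamma$. The roots $\psi_1,\dots,\psi_{n-1}$ have the form $\varepsilon_a-\varepsilon_b$, where the entries of $\gamma$ in positions $a$ and $b$ are consecutive integers. Then $|a-b|=2$ or $\{a,b\}=\{1,2\}$. For $SU(n)$, $\psi_0=\varepsilon_{n-1}-\varepsilon_n$. For $Sp(n)$, $\psi_n=2\varepsilon_{n-1}$ and $\psi_0=-2\varepsilon_n$; their coroots pair with $\rho$ to give $2$ and $-1$.
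\end{proof}

For $\eta\in W\rho$, let $D_\eta$ be the polynomial $f_v$ of a non-zero vector $v\in V_\rho$ of weight $\eta$.

\begin{lem}\label{sorting}
$\lead(D_{-\rho})=\lead(D_\gamma D_{-\gamma})=\one$.
\end{lem}
\begin{proof}
The coefficient of $x^a$ in $f_v$ is a non-zero multiple of $\langle v_\rho^*,E_{\beta_d}^{a_d}\cdots E_{\beta_1}^{a_1}v\rangle$. Apply to $v$ the highest power of $E_{\beta_1}$ that does not kill it, then the highest power of $E_{\beta_2}$ that does not kill the result, and so on. If the final vector has weight $\rho$, the powers used form $\lead(f_v)$.

Start with $v$ of weight $\eta_0=\eta\in W\rho$, and write the weight after $l$ steps as $w_l\eta_l$. Put $c=\langle\eta_{l-1},\alpha_{i_l}^\vee\rangle$. By \eqref{extremal}, the $l$-th step is
\[
\begin{array}{lll}
a_l=-c,&\eta_l=\eta_{l-1}&\text{if }c<0,\\
a_l=0,&\eta_l=s_{i_l}\eta_{l-1}&\text{if }c>0.
\end{array}
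\]
Along the word \eqref{word}, this is the insertion sort of the entries of $\eta$ into increasing order.

For $\eta=-\rho$, $\gamma$ or $-\gamma$, the first $j$ entries form an interval of integers for every $j$. Consider the block $s_{j-1}\cdots s_1$, which inserts the $j$-th entry into the sorted list of the earlier ones. If that entry is larger than the earlier ones, nothing moves and all exponents in the block are $1$. If it is smaller, it moves to the front and all exponents in the block are $0$. The first case always occurs for $-\rho$. For each $j$, it occurs for exactly one of $\gamma$ and $-\gamma$.

At the end of \eqref{word}, both $-\rho$ and $-\gamma$ have been sorted into $-\rho$. Any remaining exponents for these two are therefore $1$, and the final weight is $w_0(-\rho)=\rho$. The vector $\gamma$ has been sorted into $(1,\dots,n)$. Since \eqref{word} is the reversal of $n$ letters, the corresponding weight is already $\rho$, and any remaining exponents are $0$. Adding exponents proves the lemma.
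\end{proof}

\begin{prop}\label{interior}
The point $\kappa$ lies in the interior of $\cone$.
\end{prop}
\begin{proof}
By \eqref{extremal}, $\delta''_i(D_{-\rho})=|\langle\rho,\psi_i^\vee\rangle|$ and $\delta''_i(D_\gamma D_{-\gamma})=|\langle\gamma,\psi_i^\vee\rangle|$. Also $|\langle\gamma,\psi_0^\vee\rangle|\le n$. Lemmas \ref{heights} and \ref{sorting} show that these polynomials realize the following points $z_1,z_2\in\Gamma$:
\[
\begin{array}{c|c|c|c|c|c}
&\text{polynomial}&\lead&\delta'_1,\dots,\delta'_r&\delta''_0&\delta''_1,\dots,\delta''_r\\ \hline
z_1&D_{-\rho}&\one&1&1&2\\
z_2&D_\gamma D_{-\gamma}&\one&2&n&1
\end{array}
\]
The point $z=(1-\frac1n)z_1+\frac1nz_2\in\cone$ has exponent part $\one$, and all its other coordinates are strictly less than $2$.

The monomials $x^a$ with $a\in\{0,2\}^d$ show that $\cone$ contains $[0,2]^d\times\{(b,\dots,b)\}$ for some $b$. Mix these points into $z$ with a small weight $\epsilon>0$. We obtain points of $\cone$ whose exponent parts fill $[1-\epsilon,1+\epsilon]^d$, and whose other coordinates are fixed and still less than $2$. The polynomial $1$ shows that $\cone$ is stable under increasing those other coordinates. Hence $\cone$ contains a neighborhood of $\kappa$.
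\end{proof}

\section{The Fusion Cone}

\begin{defn}
The \emph{fusion cone} $\mathcal F$ consists of the real tuples $(k,\lambda,\mu,\nu,a)$ such that $\lambda_i,\mu_i,\nu_i\ge0$ for $0\le i\le r$, equation \eqref{weight} holds, and
\[(a;\lambda_1,\dots,\lambda_r,m_0,\dots,m_r)\in\cone,\]
with $m_i$ as in \eqref{m}. Its slice over $(k,\lambda,\mu,\nu)$ is denoted by $\Delta_k(\lambda,\mu,\nu)\subset\R^d$.
\end{defn}

The slices are bounded, since $a\ge0$ and \eqref{weight} fixes $\sum a_l\beta_l$.

\begin{thm}\label{fusion}
For $G=SU(n)$ or $Sp(n)$, the cone $\mathcal F$ is rational polyhedral. For all $k\ge0$ and $\lambda,\mu,\nu\in P_k$, the leading exponents of the non-zero elements of $\V_k(\lambda,\mu,\nu^*)$ are exactly the lattice points of $\Delta_k(\lambda,\mu,\nu)$. In particular,
\[N^{(k)\,\nu}_{\lambda\mu}=\#\big(\Delta_k(\lambda,\mu,\nu)\cap\Z^d\big).\]
\end{thm}
\begin{proof}
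By Proposition \ref{interior} and Theorem \ref{criterion}, the cone $\cone$ is rational polyhedral and each of its lattice points is realized by a polynomial. The degree bounds are invariant under conjugation by the maximal torus. Hence we may replace that polynomial by the weight component containing its leading monomial. Proposition \ref{polynomials} now gives the statement on leading exponents. The dimension of a space of polynomials equals the number of its distinct leading exponents.
\end{proof}

\begin{exmp}
For $SU(2)$, identify weights with integers. Here $d=1$, all three degree functions are the ordinary degree, and $w=-1$. The slice is given by $2a=\lambda+\nu-\mu$ and $0\le a\le\min(\lambda,\nu,k-\mu)$. These are the triangle inequalities together with $\lambda+\mu+\nu\le2k$, as in \cite{JW}.
\end{exmp}

\begin{rem}
The cone $\mathcal F$ is stable under increasing $k$. Thus the level enters only through finitely many inequalities $k\ge\ell(\lambda,\mu,\nu,a)$ with $\ell$ linear. This is a description by threshold levels of the kind proposed in \cite{BCM,RW}. For $SU(n)$ the fusion coefficients are the three-point Gromov--Witten invariants of Grassmannians \cite{Wi,Bel}, so the theorem applies to these as well.
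\end{rem}

\begin{rem}
The cone can be computed in finitely many steps. The proof of Proposition \ref{interior} gives an explicit neighborhood of $\kappa$ inside $\cone$. By Theorem \ref{criterion}, this confines the facet normals to an explicit finite set, and so leaves finitely many candidates for the extreme rays. Whether the primitive vector of a candidate lies in $\Gamma$ is a question of linear algebra in one module $V_\lambda$.
\end{rem}

\chapter{Real Polarization of Moduli Spaces}

\section{Review of Conformal Blocks}

Fix $h$ and $s$ with $2h-2+s>0$, a level $k>0$, and weights $\boldsymbol\lambda=(\lambda^1,\dots,\lambda^s)$ in $P_k$. For a stable $s$-pointed curve $\Sigma$ of genus $h$, let $\V_k(\Sigma;\boldsymbol\lambda)$ be the space of conformal blocks, and put
\[A(\Sigma)=\bigoplus_{m\ge0}\V_{mk}(\Sigma;m\boldsymbol\lambda).\]
For smooth $\Sigma$, the variety $\Proj A(\Sigma)$ is the moduli space of semistable parabolic bundles with weights $\boldsymbol\lambda/k$ \cite{Te}.

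Choose a pants decomposition. Let $\Upsilon$ be its trivalent graph, and $\Sigma_0$ the stable curve with dual graph $\Upsilon$. A \emph{labelling} assigns weights to the half-edges of $\Upsilon$, with dual weights on the two halves of each inner edge. We use the following results of Tsuchiya--Ueno--Yamada \cite{TUY} and Manon \cite{Ma1}.
\begin{enumerate}
\item[(a)] In a family of stable curves, the $A(\Sigma)$ are the fibres of a sheaf of graded algebras, each of whose graded pieces is locally free of finite rank.
\item[(b)] The algebra $A(\Sigma_0)$ has an increasing multiplicative filtration, indexed by a linear function of the labelling. In degree $m$ the associated graded algebra is
\[\bigoplus_{\text{labellings}}\ \bigotimes_{\text{vertices }p}\V_{mk}(\text{the three weights at }p),\]
where the labels lie in $P_{mk}$ and the legs carry $m\boldsymbol\lambda$. Its product is the product of three-point blocks at each vertex.
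\end{enumerate}

\begin{defn}
Order the half-edges at each vertex. The \emph{Verlinde polytope} $\Delta$ consists of the real labellings with $\boldsymbol\lambda$ on the legs, together with a point $a^p\in\Delta_k(\lambda,\mu,\nu)$ for each vertex $p$, where $(\lambda,\mu,\nu^*)$ are the labels at $p$. A \emph{lattice point} is one whose labels and vectors $a^p$ are integral.
\end{defn}

By Theorem \ref{fusion}, $\Delta$ is a rational convex polytope. It is the slice over $(k,\boldsymbol\lambda)$ of a fibre product of copies of $\mathcal F$, and the slice over $(mk,m\boldsymbol\lambda)$ is $m\Delta$. Let $S$ be the semigroup of pairs $(m,\xi)$, with $m\ge0$ and $\xi$ a lattice point of the slice over $(mk,m\boldsymbol\lambda)$. It is saturated and finitely generated. When $\Delta$ is non-empty, $X_\Delta=\Proj\C[S]$ is the normal toric variety of $\Delta$.

\section{Toric Degeneration}

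\begin{thm}\label{degeneration}
Let $G=SU(n)$ or $Sp(n)$. For every $m\ge1$, the Verlinde number $\dim\V_{mk}(\Sigma;m\boldsymbol\lambda)$ equals the number of lattice points of $m\Delta$.

Moreover, there is a flat, finitely generated graded algebra $\mathcal B$ over a smooth pointed algebraic curve such that $\mathcal B_0=\C[S]$, and $\mathcal B_t\cong A(\Sigma_t)$ with $\Sigma_t$ smooth for all but countably many $t$. Thus the moduli space degenerates to $X_\Delta$.
\end{thm}
\begin{proof}
The first statement follows from (a), (b) and Theorem \ref{fusion}.

Order $S$ first by $m$, then by filtration degree, then lexicographically by the labels, and finally lexicographically by the $a^p$. This order is compatible with addition. By (b) and Theorem \ref{fusion}, taking leading terms gives a filtration of $A(\Sigma_0)$ indexed by $S$, whose associated graded algebra is $\C[S]$. We combine the usual degeneration to this graded algebra \cite{An} with a smoothing of $\Sigma_0$.

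Choose a smoothing over an affine curve with local parameter $u$, and let $\mathcal A$ be the algebra given by (a). Choose generators $\sigma_j$ of $S$, and homogeneous elements $z_j\in\mathcal A$ whose leading terms at $u=0$ are the corresponding monomials of $\C[S]$. The $z_j$ generate $A(\Sigma_0)$. By Nakayama's lemma in each degree, they generate $\mathcal A$ over the local ring at $u=0$.

Let $g_1,\dots,g_l$ be binomials generating the ideal of relations of $\C[S]$, and let $\tau_i\in S$ be the degree of $g_i$. They lift to homogeneous relations in $\mathcal A$,
\[g_i(z)+g_i'(z)+u\,g_i''(z)=0.\]
Here $g_i'$ has constant coefficients and involves only monomials of $S$-degree less than $\tau_i$, while $g_i''$ has coefficients regular at $u=0$.

Choose an integral linear form $\varpi$ that is larger on $\tau_i$ than on the degree of each monomial of $g'_i$, for every $i$. Substitute $z_j=t^{-\varpi(\sigma_j)}Z_j$ and $u=t^K$, and multiply the $i$-th relation by $t^{\varpi(\tau_i)}$. For large $K$, the resulting equations are regular at $t=0$ and reduce there to $g_i(Z)=0$. Let $\mathcal B$ be the graded algebra that they define. Then $\mathcal B_0=\C[S]$, and for $t\ne0$ there is a homomorphism $\mathcal B_t\to A(\Sigma_t)$, where $\Sigma_t$ is the curve at $u=t^K$.

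In each degree $m$ this homomorphism is generically onto. So the generic rank of the degree $m$ part of $\mathcal B$ is at least the Verlinde number, which is the dimension of its fibre at $0$. Therefore that part is free near $0$, and the homomorphism is bijective in degree $m$ for all but finitely many $t$. This proves flatness at $0$ and the assertion on the fibres. By generic flatness, $\mathcal B$ becomes flat after we delete finitely many other points from the base.
\end{proof}

\section{Bohr--Sommerfeld Fibres}

In this section $G=SU(n)$. Identify weights with elements of the Lie algebra by the basic inner product, and let $\mathcal C_j$ be the conjugacy class of $\exp(\lambda^j/k)$. Let $\Psi$ be the moment map of $G^{2h}\circledast\mathcal C_1\circledast\cdots\circledast\mathcal C_s$. Assume that
\begin{equation}\label{regular}
\begin{gathered}
e\text{ is a regular value of }\Psi,\qquad\Psi^{-1}(e)\ne\emptyset,\\
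\lambda^1+\dots+\lambda^s\text{ lies in the root lattice.}
\end{gathered}
\end{equation}
The stabilizers on $\Psi^{-1}(e)$ are then finite, hence central, and $M=\Psi^{-1}(e)/G$ is a compact symplectic manifold. The last condition says that the center acts trivially on the pre-quantum line bundle at level $k$. So this bundle descends to $L\to M$, with curvature the symplectic form $\omega$ at level $k$. Examples are the moduli spaces with generic boundary holonomies, and the moduli spaces of stable bundles of coprime rank and degree with fixed determinant.

We use one more known fact \cite{MS,BL,Pa,Te}, with the boundary orientations chosen to match the convention for blocks.
\begin{enumerate}
\item[(c)] A smooth curve $\Sigma$ gives $M$ a complex structure for which $\omega$ is K\"ahler, $L$ is holomorphic, and $A(\Sigma)\cong\bigoplus_mH^0(M,L^m)$.
\end{enumerate}
Since $L$ is ample, $S$ has elements of every large degree $m$. Hence the affine span of $\Delta$ contains a lattice point. We identify this span with $\R^D$, and its lattice points with $\Z^D$. Theorem \ref{degeneration} gives $2D=\dim M$.

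\begin{thm}\label{BS}
Under assumption \eqref{regular}, there is a continuous surjection $F:M\to\Delta$ with the following properties.
\begin{enumerate}
\item The open set $F^{-1}(\inte\Delta)$ is dense. It is symplectomorphic to $(\R/\Z)^D\times\inte\Delta$ with the standard form, and $F$ is the projection. In particular its fibres are Lagrangian tori.
\item For $\xi\in\inte\Delta$, the restriction of $L^m$ to $F^{-1}(\xi)$ has trivial holonomy if and only if $m\xi\in\Z^D$.
\item Call any fibre $F^{-1}(\xi)$ a Bohr--Sommerfeld fibre for $L^m$ if its action variables $m\xi$ are integral. Then for every $m\ge1$ the number of these fibres is
\[\dim H^0(M,L^m)=\dim\V_{mk}(\Sigma;m\boldsymbol\lambda).\]
\end{enumerate}
\end{thm}

For the fibres over the boundary of $\Delta$, the convention in part 3 is the usual one; compare \cite{GS,JW}.

\begin{proof}
Let $\pi:\mathcal X=\Proj\mathcal B\to\mathbb D$ be the family of Theorem \ref{degeneration}, restricted to a small disc. All but countably many fibres are copies of $M$, polarized by $L$. Since the family is algebraic, we may shrink the disc so that, for every $t\ne0$, the fibre $X_t$ is smooth and $\mathcal O(1)$ is invertible along it.

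Let $O\subset X_0=X_\Delta$ be the open orbit. By flatness, $\pi$ is a submersion of complex manifolds on
\[\mathcal X^\circ=O\cup\pi^{-1}(\mathbb D\setminus\{0\}).\]
The sheaf $\mathcal O(1)$ is invertible near $O$ too, since monomials of two consecutive degrees are nowhere zero on $O$.

Embed $\mathcal X$ in $\mathbb P^N\times\mathbb D$ by $\mathcal O(c)$, for a sufficiently divisible $c$, using a basis that restricts to the monomial basis on $X_0$. Give $\mathcal O(1)$ the $c$-th root of the Fubini--Study metric. Its curvature form is $\omega'=\omega_{FS}/c$.

The torus $(\R/\Z)^D$ acts on $X_0$ and on $\mathcal O(1)|_O$. Its moment map $J:X_0\to\Delta$ is continuous and onto, and $O=J^{-1}(\inte\Delta)$ is symplectomorphic to $(\R/\Z)^D\times\inte\Delta$. By Kostant's formula, the holonomy of $\mathcal O(m)$ along the loop $b\in\Z^D$ in $J^{-1}(\xi)$ is $\exp(\pm2\pi\sqrt{-1}\,m\langle\xi,b\rangle)$. Thus parts 1 and 2 hold on $X_0$, and it remains to carry them to $M$.

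Give $\mathcal X^\circ$ the K\"ahler metric induced by $\omega'$ and the flat metric of $\mathbb D$. Let $Y$ be the lift of $-\partial/\partial(\operatorname{Re}t)$ that is orthogonal to the fibres. On $\pi^{-1}(\R)$, the field $Y$ lies in the kernel of $\omega'$. Hence its flow preserves $\omega'$ on the fibres. Parallel transport along the flow lines identifies the restrictions of $\mathcal O(1)$, together with their connections.

We claim that there are $C>0$ and $0<\vartheta<1$ with
\begin{equation}\label{loj}
|Y|\le C|t|^{-\vartheta}\qquad\text{for small }t\ne0.
\end{equation}
Up to a constant, $|Y|=|d\pi|^{-1}$. Choose a resolution of $\mathcal X$ that is an isomorphism over $t\ne0$. Near the compact zero fibre, give it a Hermitian metric dominating the pull-back of our metric. The \L ojasiewicz gradient inequality gives $|d\pi|\ge C^{-1}|\pi|^\vartheta$ for the larger metric. The same bound then holds for the smaller metric, which proves \eqref{loj}.

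Choose a small $t_0>0$ with $\mathcal B_{t_0}\cong A(\Sigma_{t_0})$. Since $t^{-\vartheta}$ is integrable, the flow maps $X_{t_0}\to X_t$ converge uniformly, as $t\downarrow0$, to a continuous map $\phi:X_{t_0}\to X_0$.

The field $Y$ is smooth near $O$. So the backward flow line from a point of $O$ enters the smooth compact fibres, and continues to $X_{t_0}$. It is the only flow line converging to that point. Therefore $\phi:\phi^{-1}(O)\to O$ is a symplectomorphism, covered by an isomorphism of line bundles with connection. The map $\phi$ is onto, since its image is compact and contains $O$. The fibres $X_{t_0}$ and $X_0$ have the same degree, hence the same volume. So $\phi^{-1}(O)$ has full measure and is dense.

Finally, identify $(X_{t_0},\mathcal O(1))$ with $(M,L)$ by (c). The forms $\omega$ and $\omega'$ are both K\"ahler, so the segment joining them consists of symplectic forms. After an isometry between the two metrics on $L$, they are the curvatures of two unitary connections. Moser's argument, with the difference of these connections as primitive, gives a symplectomorphism $\chi:(M,\omega)\to(M,\omega')$ that lifts to the line bundles with connection.

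Set $F=J\circ\phi\circ\chi$. Parts 1 and 2 follow from the corresponding statements for $J$. The Bohr--Sommerfeld fibres correspond to the points of $m\Delta\cap\Z^D$, so part 3 follows from Theorem \ref{degeneration} and (c).
\end{proof}

\begin{rem}
By part 1, the symplectic volume of $M$ is the Euclidean volume of the single convex polytope $\Delta\subset\R^D$.
\end{rem}

\end{document}
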